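\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathsf C}
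\newcommand{\sE}{\mathsf E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks[2]

\title{Uniqueness in Law for the Nonlinear Stochastic Heat Equation\\
with Spatially Rough Noise and Lipschitz Coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
$$
\partial_tu(t,x)=\partial_x^2u(t,x)+\sigma(u(t,x))\dot W(t,x),\qquad t>0,\ x\in\R,
$$
driven by a Gaussian noise, white in time, whose spatial Hurst index is $H\in(1/4,1/2)$. Hu and Wang constructed weak solutions for every Lipschitz $\sigma$. Uniqueness was known when $\sigma$ is affine, and when $\sigma(0)=0$ and $\sigma'$ is Lipschitz.

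We prove uniqueness in law for every Lipschitz $\sigma$ and every $H\in(1/4,1/2)$. The coefficient need not be differentiable and may vanish on any closed set. All solutions are Markov with one transition semigroup, which is the limit of the semigroups of the equations with mollified noise. The proof couples two equations through their noise covariances. A local linearization shows that the covariance depends on the solution in a Lipschitz way, up to a small error from the region where $\sigma(u)$ nearly vanishes.
\end{abstract}

\section{Introduction}\label{sec:intro}

Fix $H\in(1/4,1/2)$. Let $W$ be the centered Gaussian field with
$$
\E[W(t,x)W(s,y)]=\tfrac12(s\wedge t)\bigl(|x|^{2H}+|y|^{2H}-|x-y|^{2H}\bigr),
$$
and put $\dot W=\partial_t\partial_xW$. This paper concerns the stochastic heat equation
\begin{equation}\label{eq:SHE}
\partial_tu=\partial_x^2u+\sigma(u)\dot W,\qquad u(0,\cdot)=u_0,
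\end{equation}
on the real line, where $\sigma:\R\to\R$ is globally Lipschitz. Throughout,
$$
\beta:=\tfrac12-H\in(0,\tfrac14).
$$
The It\^o isometry for this noise involves the Sobolev norm of order $\beta$. A Lipschitz function acts boundedly on that Sobolev space, but in general the action is not Lipschitz. Hence the usual proof of uniqueness does not apply.

Balan, Jolis and Quer-Sardanyons~\cite{BJQ} solved \eqref{eq:SHE} for affine $\sigma$. Hu, Huang, L\^e, Nualart and Tindel~\cite{HHLNT} proved well-posedness when $\sigma(0)=0$, $\sigma'$ is Lipschitz and $u_0$ satisfies an integrability condition. Hu and Wang~\cite[Theorem~1.5]{HW} obtained weak existence for every Lipschitz $\sigma$. Their uniqueness result \cite[Theorem~1.6]{HW} treats coefficients $\sigma(t,x,u)$ for which the Lipschitz constant of $\partial_u\sigma$ decays as $|x|\to\infty$. For a coefficient depending only on $u$, this forces $\sigma$ to be affine. See \cite{QW} for the fractional heat equation. Accordingly, the recent local linearization and oscillation theorems of Qian, Tong, Wang and Xiao~\cite{QTWX} are stated for an arbitrary weak solution. To our knowledge it has been open whether \eqref{eq:SHE} determines a process, even for $\sigma(u)=\cos u$.

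For space--time white noise, Lipschitz coefficients are classical and the uniqueness problem concerns H\"older coefficients. Pathwise uniqueness holds above the exponent $3/4$ by Mytnik and Perkins~\cite{MP}, and at $3/4$ by Li, Xiong and Yang~\cite{LXY}. Below $3/4$, uniqueness in law can fail if $\sigma$ vanishes~\cite{MMP}. Han~\cite{Han1,Han2} proved uniqueness in law on the torus for uniformly nondegenerate coefficients, eventually of any positive H\"older exponent. These results do not cover $H<1/2$.

We now state the results. Let $G_t(x)=(4\pi t)^{-1/2}e^{-x^2/(4t)}$ and $P_t\phi=G_t*\phi$. Write $\la x\ra=1+|x|$ and $\Delta_h\phi(x)=\phi(x+h)-\phi(x)$. Set
$$
\omega(x)=\frac1{\cosh x},\qquad \X=L^1(\R,\omega\,\dd x),\qquad
\|\phi\|_{\mu,\kappa}=\sup_{x\in\R}\la x\ra^{-\kappa}
\Bigl(|\phi(x)|+\sup_{0<|h|\le1}\frac{|\Delta_h\phi(x)|}{|h|^\mu}\Bigr).
$$

\begin{definition}\label{def:regular}
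Let $W$ be a noise as above relative to a filtration $(\F_t)$ satisfying the usual conditions. Let $u(0)=u_0$ be $\F_0$-measurable with values in $\X$. An adapted field $u$, continuous on $(0,T]\times\R$, is a \emph{regular solution} of \eqref{eq:SHE} if the following hold.
\begin{enumerate}[label=(\alph*)]
\item For some $\mu>\beta$ and $\kappa\ge0$, we have $\sup_{s\le t\le T}\|u(t)\|_{\mu,\kappa}<\infty$ a.s.\ for every $s>0$.
\item For $0<s<t\le T$ and $x\in\R$, almost surely
$$
u(t,x)=P_{t-s}u(s)(x)+\int_s^t\int_\R G_{t-r}(x-y)\sigma(u(r,y))\,W(\dd r,\dd y).
$$
\item As $t\downarrow0$, $u(t)\to u_0$ in $\X$ in probability.
\end{enumerate}
\end{definition}

For a continuous $\phi$ of polynomial growth, let $v^\e(t;\phi)$ be the solution started from $\phi$ when $\dot W$ is replaced by its spatial mollification $P_{\e^2}\dot W$.

\begin{theorem}\label{thm:main}
Let $H\in(1/4,1/2)$ and let $\sigma$ be Lipschitz. There is a semigroup $(\cP_t)_{t>0}$ of Markov kernels on $\X$ such that the following hold for every bounded Lipschitz $F:\X\to\R$.
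\begin{itemize}
\item[(i)] Every regular solution satisfies
$$
\E[F(u(t))\mid\F_s]=\cP_{t-s}F(u(s)),\qquad 0\le s<t\le T.
$$
In particular, the law of $u$ is determined by the law of $u_0$.
\item[(ii)] $\Lip(\cP_tF)\le e^t\Lip(F)$.
\item[(iii)] $\E F(v^\e(t;\phi))\to\cP_tF(\phi)$ as $\e\downarrow0$, for every continuous $\phi$ of polynomial growth.
\end{itemize}
\end{theorem}

The theorem covers the setting of \cite{HW,QTWX}. With $\lambda(x)=(1+x^2)^{H-1}$, let $\|\cdot\|_{L^q_\lambda}$ be the norm of $L^q(\Omega\times\R,\PP\otimes\lambda\,\dd x)$. The space $\mathcal Z^q_{\lambda,T}$ consists of the fields $g$ with
$$
\sup_{0\le t\le T}\Bigl(\|g(t)\|_{L^q_\lambda}^2
+\int_\R\|\Delta_hg(t)\|_{L^q_\lambda}^2|h|^{2H-2}\,\dd h\Bigr)<\infty .
$$
Weak solutions are understood to be continuous on $(0,T]\times\R$.

\begin{corollary}\label{cor:HW}
Let $\sigma$ be Lipschitz and $u_0\in\mathcal Z^q_{\lambda,0}$ for some $q>6/(4H-1)$. Then \eqref{eq:SHE} has a weak solution in $\mathcal Z^q_{\lambda,T}$, and any two such solutions have the same law.
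\end{corollary}

The existence statement is that of \cite[Theorem~1.5]{HW}; see \cite[Proposition~2.4]{QTWX} for random $u_0$. We make no claim about pathwise uniqueness.

To see the difficulty, suppose that $u$ and $u+w$ are driven by the same noise. The increment $\Delta_h[\sigma(u+w)-\sigma(u)]$ can be as large as $|w|\wedge|h|^H$. In the It\^o isometry this acts like a white noise whose coefficient has H\"older exponent $2-1/(2H)$, and that exponent tends to $0$ as $H\downarrow1/4$. We get around this in three steps.

First, we compare covariances, and change the noise accordingly. A triangular decomposition in the Haar basis shows that the short increments of $\sigma(u)$ matter only through spatial averages of their squares. Second, we prove that these averages are Lipschitz under shifts of $u$ wherever $\sigma(u)$ is not too small. Where $\sigma(u)$ is small, $u$ is almost Lipschitz in space and its short increments can be discarded. This gives a coupling with the mollified equation whose error after time $\tau$ is about $\tau^{H+3/4}$. Third, the mollified equation is Lipschitz in $\X$ in the mean, uniformly in $\e$. The errors of $1/\tau$ steps therefore add up to about $\tau^{H-1/4}$.

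Several ingredients have precedents. The closest is Han's proof for white noise~\cite{Han2}, which couples noises through their covariances using a Haar factorization and exploits spatial cancellation. It relies on a change of measure and uniform nondegeneracy, and we use neither. The improved regularity near the zeros of the coefficient adapts an argument of Mytnik, Perkins and Sturm~\cite{MPS}. Our local linearization is a version of that in~\cite{QTWX}, with the error measured relative to $|\sigma(u)|$. We combine it with the one-step Gaussian smoothing of \cite{FP,DR}. The passage from constant to variable shifts is nonlinear Young integration, as in~\cite{CG}. The $L^1$ estimate uses the Yamada--Watanabe method~\cite{YW}.

Section~\ref{sec:prelim} sets up the framework and studies the mollified equation. Section~\ref{sec:averaging} proves the local linearization and the averaging estimate. Section~\ref{sec:cov} compares the noise covariances, and Section~\ref{sec:proof} proves the main results. The kernel estimates are in the Appendix.

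\section{Framework and preliminary estimates}\label{sec:prelim}

\subsection{Stochastic integration}

Let $\mm(\dd h)=H\beta|h|^{-1-2\beta}\dd h$, so that $\mm\{|h|>r\}=Cr^{-2\beta}$. As in \cite{HHLNT}, $W$ is a cylindrical Wiener process on the homogeneous Sobolev space $\HH=\dot H^\beta(\R)$, with norm
\begin{equation}\label{eq:norm}
\|g\|_\HH^2=\iint|\Delta_hg(x)|^2\,\dd x\,\mm(\dd h)=c_H\int|\widehat g(\xi)|^2|\xi|^{2\beta}\,\dd\xi .
\end{equation}
For predictable $g$, the integral $\int\la g_r,\dd W_r\ra$ is a continuous local martingale with quadratic variation $\int\|g_r\|_\HH^2\dd r$. We use Hardy's inequality \cite[Theorem~2.57]{BCD}:
\begin{equation}\label{eq:hardy}
\int g(x)^2|x-a|^{-2\beta}\dd x\le C\|g\|_\HH^2,\qquad a\in\R.
\end{equation}
It implies $\|g\|_{L^2(I)}\le C|I|^\beta\|g\|_\HH$ for every interval $I$.

For $p=(t,x)$ and $q=(r,y)$, put
$$
\rho(p,q)=|t-r|^{1/2}\vee|x-y|,\qquad k^p_r(y)=G_{t-r}(x-y)\one_{r<t}.
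$$
The size of a function $g$ near $x$ at scale $L$ is measured by
\begin{equation}\label{eq:A}
\cA_L(g;x)^2=\int\frac{e^{-|y-x|/L}}L
\Bigl(g(y)^2+L^{2\beta}\int_{|h|\le L}|\Delta_hg(y)|^2\mm(\dd h)\Bigr)\dd y .
\end{equation}
Lemma~\ref{lem:kernel} bounds the quadratic variation of stochastic convolutions in terms of $\cA_L$.

We write $\|\cdot\|_n$ for the norm of $L^n(\Omega)$, $\|\cdot\|_\omega$ for that of $L^2(\omega\,\dd x)$, and $\av_J$ for the average over an interval $J$. Constants may depend on $H$, $T$, $\sigma$ and other fixed data, but not on $\e$ or on the time step $\tau$ unless this is indicated.

\begin{lemma}\label{lem:self}
Let $M$ be the terminal value of a continuous local martingale started at $0$, and let $\la M\ra$ be its total quadratic variation. For $y>0$ and $n\ge1$,
$$
\E\Bigl|\frac M{y+\la M\ra^{1/2}}\Bigr|^n\le C_n\log\bigl(2+y^{-2}\E\la M\ra\bigr).
$$
\end{lemma}

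\begin{proof}
Let $A_k=\{2^k\le1+\la M\ra^{1/2}/y<2^{k+1}\}$ for $k\ge0$. Stop the martingale when its quadratic variation reaches $4^{k+1}y^2$. The Burkholder--Davis--Gundy (BDG) inequality gives $\E[|M|^{2n};A_k]\le C(2^ky)^{2n}$. By Cauchy--Schwarz, $A_k$ contributes at most $C\PP(A_k)^{1/2}$. For $k\ge1$ this is at most $C\bigl(1\wedge2^{-k}y^{-1}(\E\la M\ra)^{1/2}\bigr)$. Summing over $k$ proves the lemma.
\end{proof}

\subsection{The mollified equation}

Let $J_\e=P_{\e^2}$. By \eqref{eq:norm}, $J_\e$ is a contraction on $\HH$, and $\|J_\e g\|_\HH\le C_\e\|g\|_{L^1}$. The mollified equation is
\begin{equation}\label{eq:moll}
v(p)=P_t\phi(x)+\int_0^t\bigl\la J_\e\bigl(k_r^p\,\sigma(v(r))\bigr),\dd W_r\bigr\ra .
\end{equation}
Because of the $L^1$ bound, Picard iteration converges in the norms $\sup_{t,x}\la x\ra^{-\kappa}\|v(t,x)\|_n$. So \eqref{eq:moll} has a unique strong solution, which is continuous and Markov.

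\begin{lemma}\label{lem:contraction}
For continuous $\phi,\phi'$ of polynomial growth,
$$
\E\|v^\e(t;\phi)-v^\e(t;\phi')\|_\X\le e^t\|\phi-\phi'\|_\X .
$$
\end{lemma}

\begin{proof}
Let $w$ be the difference of the two solutions and $w^\delta=P_\delta w$. For each $x$, the process $w^\delta(t,x)$ is a semimartingale with drift $\partial_x^2w^\delta$. Its quadratic variation has density at most $C_\e(P_\delta|w|)^2$.

Take $\varphi(z)=(z^2+a^2)^{1/2}$ with $a>0$. Then $\varphi'(w^\delta)\partial_x^2w^\delta\le\partial_x^2\varphi(w^\delta)$, and also $\omega''\le\omega$. It\^o's formula and an integration by parts give
$$
\E\!\int\!\varphi(w^\delta(t))\omega\le\int\!\varphi(w^\delta(0))\omega
+\int_0^t\!\E\!\int\!\bigl[\varphi(w^\delta)+C_\e\varphi''(w^\delta)(P_\delta|w|)^2\bigr]\omega\,\dd x\,\dd r .
$$
Let $\delta\downarrow0$ and use $\varphi''(z)z^2\le a$. Then let $a\downarrow0$ and apply Gronwall's lemma.
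\end{proof}

\subsection{Moment estimates}

Fix $\beta<\mu<H$ and $\kappa\ge0$. For a random function $\phi$ and $n\ge2$, set
$$
[\phi]_n=\sup_x\la x\ra^{-\kappa}\Bigl(\|\phi(x)\|_n+\sup_{0<|h|\le1}|h|^{-\mu}\|\Delta_h\phi(x)\|_n\Bigr).
$$

\begin{lemma}\label{lem:moments}
Let $v$ solve \eqref{eq:moll}, or let $v$ be a mild solution of \eqref{eq:SHE} with $\sup_{0\le t\le T}\|v(t)\|_{\mu,\kappa}<\infty$ a.s. Suppose that $[v(0)]_n<\infty$, and put $V(t)=v(t)-P_tv(0)$. Then $\sup_{t\le T}[v(t)]_n\le C$. Moreover, for $p=(t,x)$ and $\rho(p,q)\le1$,
\begin{equation}\label{eq:moments}
\|V(p)-V(q)\|_n\le C\la x\ra^\kappa\rho(p,q)^H,\qquad
\|v(p)-v(q)\|_n\le C\la x\ra^\kappa\rho(p,q)^\mu .
\end{equation}
The constant depends on the initial datum only through $[v(0)]_n$.
\end{lemma}

\begin{proof}
Since $\mu>\beta$, Minkowski's inequality gives, for $L\le\sqrt T$,
$$
\|\cA_L(\sigma(v(r));x)\|_n\le C\la x\ra^\kappa(1+[v(r)]_n).
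$$
Apply BDG and Lemma~\ref{lem:kernel}(ii), together with $1\wedge(h^2/r)\le|h|^{2\mu}r^{-\mu}$. This yields
$$
[v(t)]_n^2\le C[v(0)]_n^2+C\int_0^t(t-r)^{H-\mu-1}\bigl(1+[v(r)]_n^2\bigr)\dd r .
$$
The singular Gronwall lemma gives the first claim, provided $[v(t)]_n$ is known to be bounded in $t$.

For \eqref{eq:moll}, such a bound, depending on $\e$, follows from $\|J_\e g\|_\HH\le C_\e\|g\|_{L^1}$. For \eqref{eq:SHE}, apply the argument to $v(t)\one_{t<\theta}$, where $\theta$ is the first time at which $\|v(t)\|_{\mu,\kappa}>A$. Then let $A\to\infty$.

A second application of Lemma~\ref{lem:kernel}(ii) gives the bound on $V$. The bound on $v$ follows by adding $P_tv(0)$.
\end{proof}

We also use the parabolic Garsia--Rodemich--Rumsey inequality; see \cite[Appendix]{DKN}. For a continuous function $V$ on a rectangle $Q$,
\begin{equation}\label{eq:GRR}
\sup_{p\ne p'\in Q}\frac{|V(p)-V(p')|^q}{\rho(p,p')^{\mu q}}
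\le C\iint_{Q^2}\frac{|V(p)-V(p')|^q}{\rho(p,p')^{\mu q+6}}\,\dd p\,\dd p' .
\end{equation}

\begin{lemma}\label{lem:HWregular}
Every weak solution in $\mathcal Z^q_{\lambda,T}$ with $q>6/(4H-1)$ is regular.
\end{lemma}

\begin{proof}
Translation by $y$ has norm at most $C\la y\ra$ on $L^q_\lambda$. So Minkowski's inequality shows that $\|\cA_L(\sigma(u(r));\cdot)\|_{L^q_\lambda}$ is bounded for $r\le T$ and $L\le\sqrt T$. Let $V(t)=u(t)-P_tu_0$. By BDG and Lemma~\ref{lem:kernel}(ii),
$$
\|V(t',\cdot+h)-V(t,\cdot)\|_{L^q_\lambda}\le C(|h|+|t-t'|^{1/2})^H,\qquad|h|\le2 .
$$
The assumption on $q$ allows us to choose $\beta<\mu<H-3/q$. Apply \eqref{eq:GRR} on $[s,T]\times[i,i+2]$, multiply by $\lambda(i)$, and sum over $i\in\mathbb Z$. The sum has finite expectation, so $V$ satisfies (a) with $\kappa=1$. The function $P_tu_0$ also satisfies (a), by H\"older's inequality and Gaussian decay.

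Property (b) follows from the stochastic Fubini theorem. Property (c) holds because $\|V(t)\|_{L^q_\lambda}\le Ct^{H/2}$ and $P_tu_0\to u_0$ in $\X$.
\end{proof}

\section{Local linearization and spatial averaging}\label{sec:averaging}

In Sections \ref{sec:averaging}, \ref{sec:cov} and \ref{sec:onestep} we make the following \emph{standing assumption}. The field $u$ is a continuous mild solution on $[0,T]\times\R$, the norm $\|u(0)\|_{\mu,\kappa}$ is bounded by a constant, and $\sup_{t\le T}\|u(t)\|_{\mu,\kappa}<\infty$ a.s. Section~\ref{sec:final} removes this assumption by conditioning.

We write $f=\sigma(u)$ and $f_r=f(r,\cdot)$, and fix $t_0\in(0,T)$. The letter $\cE$ denotes a random variable $\cE\ge1$ with finite moments of all orders. Both $\cE$ and $\kappa$ may change from line to line. By Lemma~\ref{lem:moments} and \eqref{eq:GRR}, for each $\mu'<H$ and all $p=(t,x)$, $q$ in $[t_0,T]\times\R$ with $\rho(p,q)\le1$,
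\begin{equation}\label{eq:holder}
|u(p)|\le\cE\la x\ra^\kappa,\qquad|u(p)-u(q)|\le\cE\la x\ra^\kappa\rho(p,q)^{\mu'} .
\end{equation}
In particular we may take $\mu'=1/4$.

\subsection{Increments relative to the coefficient}

\begin{proposition}\label{prop:relative}
For every $\eta>0$ there are $\cE$ and $\kappa$ with the following property. If $p=(t,x)$ and $q=(r,y)$ lie in $[t_0,T]\times\R$, $\ell\ge\rho(p,q)$, and $0<L\le\ell\wedge\sqrt T$, then
\begin{equation}\label{eq:relative}
|u(q)-u(p)|+\cA_L(f_r-f(p);y)\le\cE(1+|x|+|y|)^\kappa\,\ell^{-\eta}\bigl(|f(p)|\ell^H+\ell\bigr).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat $\eta<H-\beta$; for larger $\eta$ and $\ell\ge1$, increase $\kappa$ and use $\ell\le\rho(p,q)\vee\sqrt T$ without loss of generality. For $\theta\in[H,1]$ set
$$
\Theta(\ell)=\ell^{-\eta}(|f(p)|\ell^H+\ell^\theta).
$$
Let $\mathrm P(\theta)$ be the assertion that, for all $t_0$ and all $\eta<H-\beta$, the left side of \eqref{eq:relative} is at most $\cE(1+|x|+|y|)^\kappa\Theta(\ell)$.

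\smallskip\noindent\emph{Step 1: It is enough to bound $|u(q)-u(p)|$.}
The function $\Theta$ is increasing, and $\Theta(j\ell)\le j\Theta(\ell)$ for $j\ge1$. So the bound on $u$ gives, for every $y'$,
$$
|f_r(y')-f(p)|\le\cE(1+|x|+|y'|)^\kappa(1+|y'-y|/L)\,\Theta(\ell).
$$
The same bound with base point $(r,y')$ gives
\begin{align*}
L^\beta\Bigl(\int_{|h|\le L}|\Delta_hf_r(y')|^2\mm(\dd h)\Bigr)^{1/2}
&\le\cE\la y'\ra^\kappa L^{-\eta}\bigl(|f_r(y')|L^H+L^\theta\bigr)\\
&\le\cE\la y'\ra^\kappa\bigl(\Theta(\ell)+|f_r(y')-f(p)|\bigr).
\end{align*}
Inserting these in \eqref{eq:A} bounds the second term. In particular, \eqref{eq:holder} implies $\mathrm P(H)$.

\smallskip\noindent\emph{Step 2: $\mathrm P(\theta)$ implies $\mathrm P(\theta')$ for $\theta'=(\theta+H)\wedge1$.}
By \eqref{eq:holder} we may assume $\ell\le1$. Let $p,q\in[2t_0,T]\times\R$ and use the mild equation from time $t_0$. Since $(t,x)\mapsto P_{t-t_0}u(t_0)(x)$ is smooth there,
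$$
|u(p)-u(q)|\le\cE\la x\ra^\kappa\ell+|M|,\qquad
M=\int_{t_0}^T\bigl\la(k^p_s-k^q_s)f_s,\dd W_s\bigr\ra .
$$
Let $(\bar t,\bar x)\in\{p,q\}$ and $L=\sqrt{\bar t-s}$. Then $\rho(p,(s,\bar x))\le2(L\vee\ell)$, and $\mathrm P(\theta)$ gives
$$
\cA_L(f_s;\bar x)\le\cE\la x\ra^\kappa\bigl(|f(p)|+(L\vee\ell)^{\theta-\eta}\bigr).
$$
By Lemma~\ref{lem:kernel}(ii), the following holds pathwise:
\begin{align*}
\la M\ra&\le\cE\la x\ra^{\kappa}\int_0^{\sqrt T}L^{2H-1}\Bigl(1\wedge\frac{\ell^2}{L^2}\Bigr)
\bigl(|f(p)|+(L\vee\ell)^{\theta-\eta}\bigr)^2\dd L\\
&\le\cE\la x\ra^{\kappa}\bigl(|f(p)|\ell^H+\ell^{\theta'-\eta}\bigr)^2 .
\end{align*}
Lemma~\ref{lem:self} gives $\|M/(\ell+\la M\ra^{1/2})\|_n\le C_n\log(2\la x\ra/\ell)$ for every $n$. Note that this does not require $f(p)$ to be adapted to the integration time.

For each dyadic $\ell$, take a grid of $\rho$-mesh $\ell^4$. Over a unit spatial interval it contains at most $C\ell^{-C}$ pairs at distance at most $3\ell$. Since $n$ is arbitrary, the supremum of $\ell^\eta\la x\ra^{-1}|M|/(\ell+\la M\ra^{1/2})$ over all dyadic $\ell$ and all these pairs has finite moments of every order. By \eqref{eq:holder}, moving a point to the grid changes $u$ and $f$ by at most $\cE\la x\ra^\kappa\ell$. As $t_0$ and $\eta$ are arbitrary, $\mathrm P(\theta')$ follows.

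Three applications of Step 2 give $\mathrm P(1)$.
\end{proof}

\subsection{The averaging estimate}

From now on $\tau=4^{-m}$, with $m$ a large integer, and $\ell_0=\sqrt\tau$. Fix an integer $n_0$ and an exponent $\nu$ such that
\begin{equation}\label{eq:parameters}
n_0(\tfrac12-2\beta)\ge2,\qquad(2\beta-H)_+<\nu<\beta .
\end{equation}
Both choices are possible because $H>1/4$. Fix $t\in[t_0,T]$, and write $u(x)=u(t,x)$ and $f(x)=f(t,x)$. All estimates will be uniform in $t$. Define
$$
S(z,\delta)=|\sigma(z+\delta)-\sigma(z)|^2,\qquad
\Gamma(c,x)=\int_{\tau^{n_0}\le|h|\le\tau}S\bigl(u(x)+c,\Delta_hu(x)\bigr)\,\mm(\dd h).
$$
Our aim is to show that averages of $\Gamma(c,\cdot)$ are much more regular in $c$ than $\Gamma$ itself.

A \emph{cell} is a dyadic interval $K\subset[-m^2,m^2]$ of length $\tau$. We write $3K$ for its concentric triple. For $\alpha\in[\tau^{1-H}/2,\tau^{-1}]$, let
$$
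E_{K,\alpha}=\bigl\{\alpha/2\le|f|\le4\alpha\text{ on }[t-\tau^2,t]\times3K\bigr\}.
$$
For deterministic $Y>0$, we say that $X\prec Y$ on an event $E$ if
$$
\|\one_EX\|_n\le C_{n,\eta}\tau^{-\eta}Y\qquad\text{for all }n\ge1,\ \eta>0,
$$
uniformly in all parameters. This relation is preserved by products and integrals. It is also preserved by sums of $O(m)$ terms and by maxima of $\tau^{-O(1)}$ terms.

If $\ell\le\tau$, then $\ell\le2\alpha\ell^H$. So Proposition~\ref{prop:relative} gives
\begin{equation}\label{eq:increment}
\sup_{x\in K}\ \sup_{\tau^{n_0}\le|h|\le\tau}|h|^{-H}|\Delta_hu(x)|\prec\alpha\qquad\text{on }E_{K,\alpha}.
\end{equation}

We use a Littlewood--Paley decomposition of $S$ in the variable $z$. Choose a Schwartz function $\chi$ whose Fourier transform equals $1$ on $[-1/2,1/2]$ and is supported in $[-1,1]$. For $\Lambda\in2^{\mathbb Z}$, let $S_{\le\Lambda}$ be the convolution of $S$ in $z$ with $\Lambda\chi(\Lambda\,\cdot)$. We have $S\le C\delta^2$ and $|\partial_zS|+|\partial_\delta S|\le C|\delta|$. Therefore
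\begin{equation}\label{eq:LP1}
|S-S_{\le\Lambda}|\le C|\delta|/\Lambda,\qquad|\partial_zS_{\le\Lambda}|\le C\Lambda\delta^2 .
\end{equation}
The block $U_\Lambda=\partial_z(S_{\le\Lambda}-S_{\le\Lambda/2})$ satisfies
\begin{equation}\label{eq:LP2}
|U_\Lambda|\le C\Lambda\delta^2,\qquad|\partial_zU_\Lambda|\le C\Lambda^2\delta^2,\qquad
|\partial_\delta U_\Lambda|\le C\Lambda|\delta| .
\end{equation}
Put $\Lambda_1=\tau^{-n_0-2}$.

\begin{lemma}\label{lem:averaging}
Let $J$ be a dyadic subinterval of a cell $K$, and let $\tau^{n_0}\le|h|\le|J|$. Then
$$
\sup_{|c|\le1}\bigl|\av_J\partial_zS_{\le\Lambda_1}(u+c,\Delta_hu)\bigr|
\prec\alpha|h|^{2H}|J|^{-H}\qquad\text{on }E_{K,\alpha}.
$$
\end{lemma}

\begin{proof}
Write $E=E_{K,\alpha}$ and fix $\varrho\in(0,1/2)$. It suffices to prove the bound with an additional factor $\tau^{-4\varrho}$. By \eqref{eq:increment}, the average is Lipschitz in $c$ with a constant that is $\prec\tau^{-C}$ on $E$. Using a net, we may therefore fix $c$.

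Let $\Lambda_0$ be the least dyadic number with $\alpha\Lambda_0|J|^H\ge\tau^{-\varrho}$. Then $\tau\le\Lambda_0\le\Lambda_1$. By \eqref{eq:increment} and \eqref{eq:LP1}, the contribution of $S_{\le\Lambda_0}$ obeys the required bound. There remain $O(m)$ terms
$$
X=\av_JU_\Lambda(u+c,\Delta_hu),\qquad\Lambda_0<\Lambda\le\Lambda_1 .
$$
For each of them define $L$ by
\begin{equation}\label{eq:L}
\alpha\Lambda L^H=\tau^{-\varrho}.
\end{equation}
Then $\tau^C\le L\le|J|$.

\smallskip\noindent\emph{Step 1: Local linearization.}
Let $\bar t=t-L^2$, and set
$$
Y=P_{L^2}u(\bar t),\qquad\bar f(x)=f(\bar t,x),\qquad
\zeta(x)=\int_{\bar t}^t\bigl\la k_r^{(t,x)},\dd W_r\bigr\ra .
$$
For $x\in J$ write
$$
u(x)=Y(x)+\bar f(x)\zeta(x)+R_1,\qquad
\Delta_hu(x)=\Delta_hY(x)+\bar f(x)\Delta_h\zeta(x)+R_2 .
$$
Here $R_1$ and $R_2$ are the stochastic integrals over $[\bar t,t]$ of $f_r-\bar f(x)$ against $k_r^{(t,x)}$ and $k_r^{(t,x+h)}-k_r^{(t,x)}$, respectively.

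Apply Proposition~\ref{prop:relative} with base point $(\bar t,x)$. On $E$ it gives
$$
\sup_r\cA_{\sqrt{t-r}}(f_r-\bar f(x);x)\prec\alpha L^H,\qquad
\sup_r\cA_{\sqrt{t-r}}(f_r-\bar f(x);x+h)\prec\alpha(L\vee|h|)^H .
$$
Moreover $\int_0^{L^2}r^{H-1}(1\wedge h^2/r)\dd r\le C(L\wedge|h|)^{2H}$. Lemmas \ref{lem:kernel}(ii) and \ref{lem:self} now yield
\begin{equation}\label{eq:remainders}
R_1\prec\alpha L^{2H},\qquad R_2\prec\alpha|h|^HL^H\qquad\text{on }E .
\end{equation}

Let $\iota(x)$ be the indicator of the $\F_{\bar t}$-measurable event
$$
\bigl\{\alpha/2\le|\bar f(x)|\le4\alpha,\ |\Delta_hY(x)|\le\tau^{-\varrho}\alpha|h|^H\bigr\}.
$$
We have $\Delta_h\zeta\prec|h|^H$. With \eqref{eq:increment} and \eqref{eq:remainders}, this shows that $\PP(E,\iota(x)=0)\le C_n\tau^n$ for every $n$. Define
$$
X'=\av_J\bigl[\iota\,U_\Lambda\bigl(Y+\bar f\zeta+c,\ \Delta_hY+\bar f\Delta_h\zeta\bigr)\bigr].
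$$
By \eqref{eq:LP2}, \eqref{eq:L} and \eqref{eq:remainders}, on $E$,
$$
X-X'\prec\Lambda^2\alpha^2|h|^{2H}\cdot\alpha L^{2H}+\Lambda\alpha|h|^H\cdot\alpha|h|^HL^H
\le2\tau^{-2\varrho}\alpha|h|^{2H}.
$$

\smallskip\noindent\emph{Step 2: The conditional mean of $X'$.}
The field $\zeta$ is stationary, Gaussian and independent of $\F_{\bar t}$. Its spectral density is a constant multiple of
$$
\mathsf s(\xi)=|\xi|^{2\beta}\,\frac{1-e^{-2L^2\xi^2}}{2\xi^2}\asymp|\xi|^{2\beta}(L^2\wedge\xi^{-2}).
$$
The sum $\zeta(x)+\zeta(x+h)$ is independent of $\Delta_h\zeta(x)$. Its variance is at least a constant times
$$
L^{2-2\beta}\int_{1/L}^{2/L}(1+\cos h\xi)\,\dd\xi\ge c_0L^{2H},
$$
with $c_0>0$ independent of $h$ and $L$.

Condition on $\F_{\bar t}$ and $\Delta_h\zeta(x)$, and suppose $\iota(x)=1$. The first argument of $U_\Lambda$ is then Gaussian with variance at least $c_1\alpha^2L^{2H}=c_1\tau^{-2\varrho}\Lambda^{-2}$. The Fourier transform of $U_\Lambda$ in $z$ is supported in $\Lambda/4\le|\xi|\le\Lambda$. So this Gaussian average reduces its supremum norm by a factor $C\exp(-c_2\tau^{-2\varrho})$; see \cite[Lemma~2.4]{BCD}. Hence $\E[X'\mid\F_{\bar t}]\prec\tau^n$ for every $n$.

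\smallskip\noindent\emph{Step 3: The fluctuation of $X'$.}
Since $2H+2\beta=1$, we have $\mathsf s(\xi)\le CL^{1+2H}$ and $|e^{ih\xi}-1|^2\mathsf s(\xi)\le C|h|^{2H}L$. Plancherel's identity gives, for deterministic $\theta_1,\theta_2\in L^2(J)$,
\begin{equation}\label{eq:variance}
\Var\bigl(\av_J(\theta_1\zeta+\theta_2\Delta_h\zeta)\bigr)
\le C\frac L{|J|}\av_J\bigl(L^{2H}\theta_1^2+|h|^{2H}\theta_2^2\bigr).
\end{equation}
Given $\F_{\bar t}$, the variable $X'$ is a $C^1$ functional of $\zeta$. The squared norm of its Malliavin derivative $DX'$ is the left side of \eqref{eq:variance}, evaluated at $\theta_1=\iota\bar f\,\partial_zU_\Lambda$ and $\theta_2=\iota\bar f\,\partial_\delta U_\Lambda$.

The definition of $\iota$ gives $\iota\,(\Delta_hY+\bar f\Delta_h\zeta)\prec\tau^{-\varrho}\alpha|h|^H$ on all of $\Omega$. By \eqref{eq:LP2} and \eqref{eq:L},
$$
L^H|\theta_1|+|h|^H|\theta_2|\prec\tau^{-3\varrho}\Lambda\alpha^2|h|^{2H}.
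$$
The Gaussian Poincar\'e inequality in $L^n$ \cite[Theorem~2.2]{Pisier} bounds the $L^n$ norm of $X'-\E[X'\mid\F_{\bar t}]$ by $C_n$ times that of $\|DX'\|$. Also $(L/|J|)^{1/2}\le(L/|J|)^H=\tau^{-\varrho}(\alpha\Lambda|J|^H)^{-1}$. We conclude that
$$
X'-\E[X'\mid\F_{\bar t}]\prec\tau^{-4\varrho}\alpha|h|^{2H}|J|^{-H}.
$$
Adding the three steps and summing over $\Lambda$ completes the proof.
\end{proof}

For a cell $K$ with midpoint $x_K$, write $\alpha_K=|f(x_K)|$.

\begin{proposition}\label{prop:active}
Let $\eta>0$. There is a random family of cells, called \emph{active}, such that each active cell $K$ has the following properties.
\begin{itemize}
\item[(i)] We have $0<\alpha_K/2\le|f|\le2\alpha_K$ on $3K$. Moreover, $\int_{|h|\le\tau}|\Delta_hu(x)|^2\mm(\dd h)\le\tau^{-\eta}$ for $x\in K$.
\item[(ii)] For every dyadic $J\subset K$ and all $c,c'\in[-1,1]$,
$$
\bigl|\av_J\bigl(\Gamma(c,\cdot)-\Gamma(c',\cdot)\bigr)\bigr|
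\le\tau^{-\eta}\alpha_K\bigl(|J|^{-\nu}|c-c'|+\tau^2\one_{|J|\ge\tau^{n_0}}\bigr).
$$
\end{itemize}
Furthermore, let $\cG$ be the set of $(x,h)$ such that $x$ lies in an active cell and $\tau^{n_0}\le|h|\le\tau$. Then
\begin{equation}\label{eq:inactive}
\E\int\omega(x)\int_{|h|\le\tau}\one_{\cG^c}(x,h)|\Delta_hu(x)|^2\,\mm(\dd h)\,\dd x\le C\tau^{2-2\beta-\eta}.
\end{equation}
\end{proposition}

\begin{proof}
Call an event negligible if its probability is $O(\tau^n)$ for every $n$. Suppose $\alpha_K\ge\tau^{1-H}$. By Proposition~\ref{prop:relative}, the oscillation of $f$ on $[t-\tau^2,t]\times3K$ is at most $\cE m^{2\kappa}\tau^{H/2}\alpha_K$. Together with \eqref{eq:holder}, this shows that outside a negligible event every such cell satisfies (i). Outside that event, $E_{K,\alpha}$ also holds for the dyadic $\alpha$ with $\alpha\le\alpha_K<2\alpha$.

For (ii), split the integral defining $\Gamma$ at $|h|=|J|$. For $|h|>|J|$, use $|\partial_zS|\le C|\delta|$, \eqref{eq:increment}, and
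$$
\int_{|J|<|h|\le1}|h|^H\mm(\dd h)\le C|J|^{-\nu}.
$$
This treats all $J$ simultaneously. The range $|h|\le|J|$ is present only if $|J|\ge\tau^{n_0}$. There, replacing $S$ by $S_{\le\Lambda_1}$ makes an error $\prec\alpha\tau^2$, by \eqref{eq:increment} and \eqref{eq:LP1}. By Lemma~\ref{lem:averaging}, the remaining average has Lipschitz constant in $c$
$$
\prec\alpha|J|^{-H}\int_{|h|\le|J|}|h|^{2H}\mm(\dd h)=C\alpha|J|^{H-2\beta}\le C\alpha|J|^{-\nu}.
$$
Only $\tau^{-O(1)}$ triples $(K,J,\alpha)$ occur in this range. So (ii) also holds outside a negligible event.

On the union of these negligible events, declare no cell active. Otherwise declare $K$ active when $\alpha_K\ge\tau^{1-H}$.

It remains to prove \eqref{eq:inactive}. By \eqref{eq:holder} with $\mu'=1/4$, the negligible event and the region $|x|>m^2$ contribute $O(\tau^2)$. By \eqref{eq:parameters}, so does the range $|h|<\tau^{n_0}$. Finally, let $x$ lie in a cell with $\alpha_K<\tau^{1-H}$. Apply Proposition~\ref{prop:relative}, first at $x_K$ and then at $x$. For any small $\eta'>0$,
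$$
|f(x)|\le\cE m^{2\kappa}\tau^{1-H},\qquad
|\Delta_hu(x)|\le\cE m^{4\kappa}\tau^{1-H}|h|^{H-\eta'}\quad(|h|\le\tau).
$$
These cells contribute at most $Cm^C\tau^{2-2\beta-2\eta'}$. Take $\eta'<\eta/2$.
\end{proof}

\section{Comparison of the noise covariances}\label{sec:cov}

\subsection{A distance between Gaussian noises}

Let $\cB$ be the orthonormal Haar basis of $L^2(\R)$ with coarsest scale $\ell_0$. It consists of the normalized indicators of the dyadic intervals of length $\ell_0$, and the Haar wavelets on all dyadic intervals of length at most $\ell_0$. For $\psi\in\cB$, let $I_\psi$ be its supporting interval, with length $\ell_\psi$ and midpoint $x_\psi$. Write $\phi_\psi=\int\phi\psi$, and set
$$
a_\psi=\omega(x_\psi)\,\ell_\psi^{3/2}\ell_0^{1/2},\qquad
\cN(w)^2=\|w\|_\omega^2+\ell_0^{2\beta}\int_{|h|\le\ell_0}\|\Delta_hw\|_\omega^2\,\mm(\dd h).
$$
Since $\psi^2=\one_{I_\psi}/\ell_\psi$, every $g\ge0$ satisfies
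\begin{equation}\label{eq:sumrule}
\sum_{\ell_\psi=\ell}a_\psi\int\psi^2g\le C(\ell\ell_0)^{1/2}\int g\,\omega,\qquad
\sum_{\psi\in\cB}a_\psi\int\psi^2g\le C\tau^{1/2}\int g\,\omega .
\end{equation}

Let $B$ be a linear map from $\operatorname{span}\cB$ into a Hilbert space, and put
$$
|B|_*^2=\sum_\psi a_\psi\|B\psi\|^2 .
$$
If this is finite, the covariance $\la B\psi,B\psi'\ra$ defines a centered Gaussian measure on the weighted space $\ell^2(\cB,a)$. Let $\cW(B,B')$ be the quadratic Wasserstein distance between two such measures. It depends only on the quadratic forms $\|B\phi\|^2$ and $\|B'\phi\|^2$. For maps into the same space, using the same Gaussian noise gives
\begin{equation}\label{eq:sync}
\cW(B,B')\le|B-B'|_* .
\end{equation}

For a function $g$, let $B_g\phi=g\phi\in\HH$. By \eqref{eq:norm}, we may identify $B_g\phi$ with the function $\Delta_h(g\phi)(x)$ in $L^2(\dd x\,\mm(\dd h))$.

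\begin{lemma}\label{lem:triangular}
Suppose that for all $\phi\in\operatorname{span}\cB$,
$$
\|B'\phi\|^2=\|B\phi\|^2+\sum_\psi\phi_\psi\,\cL_\psi(\phi),
$$
where each $\cL_\psi$ is linear and $|\cL_\psi(\phi)|\le r_\psi\|B\phi\|$. Then $\cW(B,B')^2\le\sum_\psi a_\psi r_\psi^2$.
\end{lemma}

\begin{proof}
By the Riesz representation theorem, there are vectors $R\psi$ with $\|R\psi\|\le r_\psi/2$ and $\cL_\psi(\phi)=2\la R\psi,B\phi\ra$. Extend $R$ linearly. Then
$$
\|B'\phi\|^2+\|R\phi\|^2=\|(B+R)\phi\|^2 .
$$
So $B+R$ and the direct sum $B'\oplus R$ define the same Gaussian measure. By \eqref{eq:sync},
$$
\cW(B,B')\le\cW(B,B+R)+\cW(B'\oplus R,B'\oplus0)\le2|R|_* .\qedhere
$$
\end{proof}

\subsection{The Lipschitz estimate}

\begin{proposition}\label{prop:key}
Let $\eta>0$ and $t\in[t_0,T]$. There is a random variable $Z\ge0$ with $\E Z\le C\tau^{2H+3/2-\eta}$ such that, almost surely, every continuous function $w$ with $\cN(w)<\infty$ satisfies
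\begin{equation}\label{eq:key}
\cW\bigl(B_{\sigma(u(t))},B_{\sigma(u(t)+w)}\bigr)^2\le C\tau^{2H-1/2-\eta}\,\cN(w)^2+Z .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\eta<1$. Take the active cells from Proposition~\ref{prop:active} with $\eta/2$ in place of $\eta$. The rest of the argument is deterministic.

Let $b=\sigma(u+w)-f$, and let $c(x)$ be the truncation of $w(x)$ to $[-1,1]$. Then $\cN(c)\le\cN(w)$. Define
$$
\tilde b(x,h)=\sigma\bigl(u(x+h)+c(x)\bigr)-\sigma\bigl(u(x)+c(x)\bigr)-\Delta_hf(x),
$$
so that $|\tilde b(x,h)|\le C|w(x)|$. We pass through the intermediate map
$$
\widetilde B\phi(x,h)=\Delta_h(f\phi)(x)+\one_\cG(x,h)\,\phi(x)\,\tilde b(x,h).
$$
Put
$$
\gamma_\psi(x)=\int_{|h|\le\tau}|\Delta_h\psi(x)|^2\mm(\dd h).
$$
Lemma~\ref{lem:gridhardy} states that
\begin{equation}\label{eq:gamma}
\sum_\psi a_\psi\int w^2\gamma_\psi\le C\tau^{H}\cN(w)^2 .
\end{equation}
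Note that $H>2H-\frac12=\frac12-2\beta$.

\smallskip\noindent\emph{Step 1: From $B_{f+b}$ to $\widetilde B$.}
We have
$$
(B_{f+b}-\widetilde B)\psi=\Delta_h(b\psi)-\one_\cG\,\psi\,\tilde b .
$$
The range $|h|>\tau$ contributes at most $C\tau^{-2\beta}\int\psi^2w^2$ to its squared norm. For $|h|\le\tau$, it equals
$$
b(x+h)\Delta_h\psi(x)+\psi(x)\bigl(\Delta_hb(x)-\one_\cG\tilde b(x,h)\bigr).
$$
The first term contributes at most $C\int w^2\gamma_\psi$. For the second, the Lipschitz property of $\sigma$ gives
$$
|\Delta_hb-\one_\cG\tilde b|\le C|\Delta_hw|+C|\Delta_hu|\bigl(\one_{\cG^c}+\one_\cG\one_{|w(x)|>1}\bigr).
$$
Use $\one_{|w|>1}\le w^2$ and Proposition~\ref{prop:active}(i). Summing with \eqref{eq:sumrule} and \eqref{eq:gamma}, we obtain
\begin{equation}\label{eq:step1}
|B_{f+b}-\widetilde B|_*^2\le C\tau^{1/2-2\beta-\eta}\cN(w)^2+Z_1,
\end{equation}
where
$$
Z_1=C\tau^{1/2}\int\omega(x)\int_{|h|\le\tau}\one_{\cG^c}|\Delta_hu(x)|^2\mm(\dd h)\dd x .
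$$
By \eqref{eq:inactive}, $\E Z_1\le C\tau^{5/2-2\beta-\eta}=C\tau^{2H+3/2-\eta}$.

\smallskip\noindent\emph{Step 2: The covariance of $\widetilde B$.}
Let $D(x)=\Gamma(c(x),x)-\Gamma(0,x)$ on the active cells, and $D=0$ elsewhere. Since $\Delta_h(f\phi)=f(x+h)\Delta_h\phi+\phi(x)\Delta_hf$, expanding the square gives
\begin{equation}\label{eq:expand}
\|\widetilde B\phi\|^2-\|B_f\phi\|^2
=2\iint_\cG\phi(x)f(x+h)\,\tilde b(x,h)\,\Delta_h\phi(x)\,\dd x\,\mm(\dd h)+\int D\phi^2 .
\end{equation}
We put both terms in the form required by Lemma~\ref{lem:triangular}.

The first term is $\sum_\psi\phi_\psi\cL^1_\psi(\phi)$, where $\cL^1_\psi$ is obtained by replacing $\Delta_h\phi$ with $\Delta_h\psi$. On $\cG$ we have $|f(x+h)|\le4|f(x)|$. Let $d_\psi(x)$ be the distance from $x$ to the jump points of $\psi$, of which there are at most three. Then $\Delta_h\psi(x)=0$ for $|h|<d_\psi(x)$. By Cauchy--Schwarz in $h$, then in $x$, and by \eqref{eq:hardy},
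$$
|\cL^1_\psi(\phi)|\le C\int|f\phi|\,d_\psi^{-\beta}\,|w|\,\gamma_\psi^{1/2}
\le C\Bigl(\int w^2\gamma_\psi\Bigr)^{1/2}\|f\phi\|_\HH .
$$
The total cost of these functionals is therefore bounded by \eqref{eq:gamma}.

For the second term, let $\sE_j$ denote averaging over the dyadic intervals of length $2^{-j}$. The cells belong to level $j=2m$. We have the finite expansion
$$
\phi^2=(\sE_{2m}\phi)^2+\sum_{j\ge2m}(\sE_{j+1}\phi-\sE_j\phi)(\sE_{j+1}\phi+\sE_j\phi).
$$
Expand the first factor of each product in $\cB$. This gives $\int D\phi^2=\sum_\psi\phi_\psi\int g_\psi\phi$, where
$$
g_\psi=\begin{cases}
\psi\,\sE_{2m}D,&\ell_\psi>\tau,\\
\psi\,\sE_{j+1}D+\sE_j(\psi\,\sE_{j+1}D),&\ell_\psi=2^{-j}\le\tau .
\end{cases}
$$
Each $g_\psi$ vanishes outside $I_\psi$ and outside the active cells. Quotients by $f$ are set equal to $0$ outside the active cells.

For $\ell_\psi=2^{-j}$, put $j'=(j+1)\vee2m$. By \eqref{eq:hardy} and Proposition~\ref{prop:active}(i),
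\begin{align}
\Bigl|\int g_\psi\phi\Bigr|
&\le\|g_\psi/f\|_{L^2}\|f\phi\|_{L^2(I_\psi)}\notag\\
&\le C\ell_\psi^\beta\Bigl(\int\psi^2\,|(\sE_{j'}D)/f|^2\Bigr)^{1/2}\|f\phi\|_\HH .\label{eq:diagonal}
\end{align}

\smallskip\noindent\emph{Step 3: The averages of $D$.}
Let $c_i=\sE_ic$ and $j\ge2m$. On an active cell,
$$
D(x)=\Gamma(c_j(x),x)-\Gamma(0,x)+\sum_{i\ge j}\bigl[\Gamma(c_{i+1}(x),x)-\Gamma(c_i(x),x)\bigr].
$$
The series converges uniformly, because $c$ is continuous and $\Gamma$ is Lipschitz in its first argument. In the $i$th term, both shifts are constant on each dyadic interval of level $i+1$. So Proposition~\ref{prop:active}(ii) applies there, and
$$
\frac{|\sE_jD|}{|f|}\le C\tau^{-\eta/2}\Bigl(2^{j\nu}|c_j|+\sum_{i\ge j}2^{i\nu}\,\sE_j|c_{i+1}-c_i|+m\tau^2\Bigr).
$$
For any interval $J$,
$$
\int_J|c-\av_Jc|^2\le C|J|^{2\beta}\int_J\int_{|h|\le|J|}|\Delta_hc|^2\,\mm(\dd h)\,\dd x .
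$$
Hence $\|c_{i+1}-c_i\|_\omega\le C(2^{-i}/\ell_0)^\beta\cN(w)$. Since $\nu<\beta$, we can sum over $i$ to get
$$
\|(\sE_jD)/f\|_\omega\le C\tau^{-\eta/2}\bigl(2^{j\nu}\cN(w)+m\tau^2\bigr).
$$
By \eqref{eq:sumrule}, the total cost of the functionals in \eqref{eq:diagonal} is at most
$$
C\tau^{-\eta}\sum_{\ell\le\ell_0}(\ell\ell_0)^{1/2}\ell^{2\beta}
\bigl((\ell\wedge\tau)^{-2\nu}\cN(w)^2+m^2\tau^4\bigr)
\le C\tau^{1/2-2\beta-\eta}\cN(w)^2+C\tau^3,
$$
where $\ell$ runs over dyadic lengths.

Lemma~\ref{lem:triangular} now bounds $\cW(B_f,\widetilde B)^2$ by an expression of the same form. Together with \eqref{eq:sync} and \eqref{eq:step1}, this proves \eqref{eq:key} with $Z=2Z_1+C\tau^3$.
\end{proof}

\section{Uniqueness in law}\label{sec:proof}

\subsection{Coupling over one time step}\label{sec:onestep}

\begin{proposition}\label{prop:onestep}
Under the standing assumption, let $0<\eta<2H-1/2$. There are $C,c_0,\tau_0>0$ such that the following holds for $\tau=4^{-m}\le\tau_0$, $\e\in(0,1)$ and $s\in[t_0,T-\tau]$.

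On an extension of the filtered probability space there is a cylindrical Wiener process $W'$ such that the solution $v$ of the mollified equation driven by $W'$, with $v(s)=u(s)$, satisfies
$$
\frac1\tau\int_s^{s+\tau}\E\|v(t)-u(t)\|_\X^2\,\dd t\le C\bigl(\tau^{2H+3/2-\eta}+\e^{c_0}\bigr).
$$
\end{proposition}

\begin{proof}
\emph{Step 1: Realizing the distance $\cW$.}
Let $B,B'$ be maps into $\HH$ with finite $|\cdot|_*$. For a linear contraction $\sC$ on $\HH$, define
$$
A^\sC(B,B')\phi=\bigl(\sC^*B'\phi-B\phi,\ (I-\sC\sC^*)^{1/2}B'\phi\bigr)\in\HH\oplus\HH .
$$
This is $1$-Lipschitz in each of $B$ and $B'$ for the norm $|\cdot|_*$, and
\begin{equation}\label{eq:AC}
|A^\sC(B,B')|_*^2=|B|_*^2+|B'|_*^2-2\sum_\psi a_\psi\la\sC B\psi,B'\psi\ra .
\end{equation}
Let $(X,X')$ be any coupling of the two Gaussian measures. The maps $B\psi\mapsto X_\psi$ and $B'\psi\mapsto X'_\psi$ extend to partial isometries $V,V':\HH\to L^2(\Omega)$. For $\sC=V'^*V$, the right side of \eqref{eq:AC} is the cost of that coupling. Therefore
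$$
\inf_\sC|A^\sC(B,B')|_*\le\cW(B,B').
$$
The expression \eqref{eq:AC} is continuous on the set of contractions in the weak operator topology. So we may choose a minimizer up to an error $\e$ from a fixed countable dense set, and this choice is measurable in $(B,B')$.

\smallskip\noindent\emph{Step 2: Construction.}
Adjoin an independent cylindrical Wiener process $\widetilde W$. Partition $[s,s+\tau]$ by points $r_i$ with mesh at most $\e$, and write $f'_r=\sigma(v(r))$.

Suppose that $v$ has been constructed up to time $r_i$. For $r\in(r_i,r_{i+1}]$, let $\sC_r$ be the contraction selected for $(B_{f_{r_i}},B_{f'_{r_i}})$, and set
$$
\la g,\dd W'_r\ra=\la\sC_r^*g,\dd W_r\ra+\la(I-\sC_r\sC_r^*)^{1/2}g,\dd\widetilde W_r\ra .
$$
Continue $v$ to time $r_{i+1}$ as the strong solution driven by $W'$. By L\'evy's characterization, $W'$ is a cylindrical Wiener process for the enlarged filtration. In particular, Lemma~\ref{lem:moments} applies to $v$.

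Put $A_r=A^{\sC_r}(B_{f_r},J_\e B_{f'_r})$, and choose $\beta<\beta'<\mu'<\mu\wedge\frac14$. Let $g$ be $f_r-f_{r_i}$ or $f'_r-f'_{r_i}$. By \eqref{eq:moments}, for $|h|\le1$,
$$
\|g(x)\|_2+|h|^{-\mu'}\|\Delta_hg(x)\|_2\le C\la x\ra^\kappa\e^{(\mu-\mu')/2}.
$$
Also, $I-J_\e$ maps $\dot H^{\beta'}$ to $\HH$ with norm at most $C\e^{\beta'-\beta}$. By Lemma~\ref{lem:products} and the Lipschitz property in Step 1, there is $c_0>0$ such that
\begin{equation}\label{eq:Ar}
\E|A_r|_*^2\le2\,\E\,\cW(B_{f_r},B_{f'_r})^2+C\e^{c_0}.
\end{equation}

\smallskip\noindent\emph{Step 3: The energy estimate.}
The difference $w=v-u$ satisfies
$$
w(t,x)=\int_s^t\bigl\la A_rk_r^{(t,x)},\dd(W,\widetilde W)_r\bigr\ra .
$$
By Lemma~\ref{lem:products}, $A_rk_r^{(t,x)}=\sum_\psi P_{t-r}\psi(x)\,A_r\psi$. The It\^o isometry, Fubini's theorem and Lemma~\ref{lem:smoothing} give
$$
\int_s^{s+\tau}\E\,\cN(w(t))^2\dd t\le C\int_s^{s+\tau}\E|A_r|_*^2\dd r .
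$$
By \eqref{eq:Ar} and Proposition~\ref{prop:key}, the right side is at most
$$
C\tau^{2H-1/2-\eta}\int_s^{s+\tau}\E\,\cN(w(r))^2\dd r+C\tau\bigl(\tau^{2H+3/2-\eta}+\e^{c_0}\bigr).
$$
The integral is finite by Lemma~\ref{lem:moments}. For small $\tau$, the first term can therefore be absorbed into the left side. Since $\|w\|_\X\le C\cN(w)$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:HW}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a bounded Lipschitz $F$, and put $\Phi_t^\e(\phi)=\E F(v^\e(t;\phi))$. By Lemma~\ref{lem:contraction}, $\Phi^\e_t$ extends to $\X$ with
\begin{equation}\label{eq:equiLip}
\Lip(\Phi^\e_t)\le e^t\Lip(F).
\end{equation}
Let $u$ be a regular solution. We first prove that, for $0<s<t\le T$,
\begin{equation}\label{eq:limit}
\Phi^\e_{t-s}(u(s))\longrightarrow\E[F(u(t))\mid\F_s]\qquad\text{in }L^1(\Omega),\text{ as }\e\downarrow0 .
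\end{equation}

\smallskip\noindent\emph{Step 1: Reduction to the standing assumption.}
We may decrease $\mu$ so that $\mu<H$. Condition on the event $\{\|u(s/2)\|_{\mu,\kappa}\le A\}\in\F_{s/2}$, and move the time origin to $s/2$. The standing assumption then holds. These events exhaust $\Omega$ as $A\to\infty$, and $F$ is bounded. It is therefore enough to prove \eqref{eq:limit} under the standing assumption, with $t_0=s$.

\smallskip\noindent\emph{Step 2: Summing the local errors.}
Fix $0<\eta<2H-1/2$ and $\tau\le\tau_0$. Starting from $s_0=s$, we choose deterministic times $s_k$ as long as $s_k+\tau\le t$. By Proposition~\ref{prop:onestep}, there is $s_{k+1}\in[s_k+\tau/2,s_k+\tau]$ such that the coupled solution $v$ started from $u(s_k)$ satisfies
$$
\E\|v(s_{k+1})-u(s_{k+1})\|_\X\le C\bigl(\tau^{H+3/4-\eta/2}+\e^{c_0/2}\bigr).
$$
Let $\Psi_k=\Phi^\e_{t-s_k}(u(s_k))$. The Markov property of the mollified equation gives
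$$
\Psi_k=\E\bigl[\Phi^\e_{t-s_{k+1}}(v(s_{k+1}))\mid\F_{s_k}\bigr].
$$
Hence, by \eqref{eq:equiLip},
$$
\E\bigl|\E[\Psi_{k+1}\mid\F_{s_k}]-\Psi_k\bigr|\le C\bigl(\tau^{H+3/4-\eta/2}+\e^{c_0/2}\bigr).
$$
This inequality involves only the original probability space.

There are at most $2T/\tau$ steps. At the last time $s_k$ we have $t-s_k<\tau$, and \eqref{eq:moments} gives $\E|F(u(t))-\Psi_k|\le C\tau^{\mu/2}$. Summing, we obtain
$$
\E\bigl|\E[F(u(t))\mid\F_s]-\Phi^\e_{t-s}(u(s))\bigr|
\le C\bigl(\tau^{H-1/4-\eta/2}+\tau^{-1}\e^{c_0/2}+\tau^{\mu/2}\bigr).
$$
Letting $\e\downarrow0$ and then $\tau\downarrow0$ proves \eqref{eq:limit}.

\smallskip\noindent\emph{Step 3: The initial time.}
Let $t<T$, and apply \eqref{eq:limit} on $[s,s+t]$ for small $s>0$. By \eqref{eq:equiLip}, uniformly in $\e$,
$$
|\Phi^\e_t(u(s))-\Phi^\e_t(u_0)|\le C\bigl(1\wedge\|u(s)-u_0\|_\X\bigr).
$$
As $s\downarrow0$, the right side tends to $0$ in $L^1(\Omega)$, and $F(u(s+t))\to F(u(t))$ a.s. Conditioning on $\F_0$, we find that \eqref{eq:limit} also holds for $s=0$ and $t<T$.

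\smallskip\noindent\emph{Step 4: The semigroup.}
For $\phi\in C_c^\infty(\R)$, regular solutions exist on every finite time interval, by \cite[Theorem~1.5]{HW} and Lemma~\ref{lem:HWregular}. By Step 3, the law of $v^\e(t;\phi)$ converges weakly to the law of any such solution at time $t$. Call this law $\cP_t(\phi,\cdot)$.

By \eqref{eq:equiLip}, the map $\phi\mapsto\cP_t(\phi,\cdot)$ is Lipschitz for the bounded Lipschitz metric, which is complete. It therefore extends to $\X$, and $\Phi^\e_t\to\cP_tF$ pointwise on $\X$. This proves (ii) and (iii).

Now \eqref{eq:limit} gives (i), except when $(s,t)=(0,T)$. The map $t\mapsto\cP_tF(\phi)$ is continuous for $\phi\in C_c^\infty(\R)$, and hence for all $\phi$ by (ii). So the remaining case follows by letting $t\uparrow T$. The semigroup property follows from (i) for $\phi\in C_c^\infty(\R)$, and then from (ii) for all $\phi$.

Finally, (i) determines all finite-dimensional distributions of $u$ from the law of $u_0$. Since $u$ is continuous on $(0,T]\times\R$, it determines the law of $u$.
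\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HW}]
By Lemma~\ref{lem:HWregular}, every weak solution in $\mathcal Z^q_{\lambda,T}$ is regular. Theorem~\ref{thm:main}(i) gives the uniqueness.
\end{proof}

\appendix
\section{Auxiliary kernel estimates}

\subsection{Heat-kernel estimates}

\begin{lemma}\label{lem:kernel}
\begin{itemize}
\item[(i)] If $|\varphi(z)|+|\varphi'(z)|\le Ce^{-|z|}$, then $\|\varphi((\cdot-x)/L)\,g\|_\HH\le CL^H\cA_L(g;x)$.
\item[(ii)] For $p=(t,x)$ and $r<t$,
$$
\|k^p_rg\|_\HH^2\le C(t-r)^{H-1}\cA_{\sqrt{t-r}}(g;x)^2 .
$$
For $p_i=(t_i,x_i)$ with $\rho(p_1,p_2)\le\ell$,
$$
\|(k_r^{p_1}-k_r^{p_2})g\|_\HH^2\le C\sum_{i:\,t_i>r}(t_i-r)^{H-1}
\Bigl(1\wedge\frac{\ell^2}{t_i-r}\Bigr)\cA_{\sqrt{t_i-r}}(g;x_i)^2 .
$$
Here $\int_0^\infty r^{H-1}(1\wedge\ell^2/r)\,\dd r=C\ell^{2H}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), scaling reduces to $L=1$ and $x=0$. In \eqref{eq:norm}, the range $|h|>1$ contributes at most $C\|\varphi g\|_{L^2}^2$. For $|h|\le1$, use
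$$
|\Delta_h(\varphi g)(y)|\le Ce^{-|y|}\bigl(|\Delta_hg(y)|+|h||g(y)|\bigr).
$$
The first bound in (ii) is a special case of (i).

For the second, let $t_1\le t_2$. If $t_1-r<\ell^2$, then $t_2-r\le2\ell^2$, and we estimate the two kernels separately. Otherwise put $L=\sqrt{t_1-r}$. By the mean value theorem,
$$
k_r^{p_1}-k_r^{p_2}=\frac\ell{L^2}\,\varphi\Bigl(\frac{\cdot-x_1}L\Bigr)
$$
for some $\varphi$ as in (i).
\end{proof}

\subsection{Estimates in the Haar basis}

We use the notation of Section~\ref{sec:cov}. The definition of $\cN$ extends to functions with values in a Hilbert space.

\begin{lemma}\label{lem:smoothing}
If $|A|_*<\infty$, then
$$
\int_0^\tau\cN\Bigl(\sum_\psi(P_t\psi)\,A\psi\Bigr)^2\dd t\le C|A|_*^2 .
$$
\end{lemma}

\begin{proof}
Let $g_\ell=\sum_{\ell_\psi=\ell}\psi\,A\psi$. If $\ell<\ell_0$, then $g_\ell$ is the derivative of a function with $\|\cdot\|_\omega$ norm at most $C\ell\|g_\ell\|_\omega$. We use Young's inequality together with $\omega(x)\le e^{|x-y|}\omega(y)$. For $\ell\le\ell_0$, $t\le\tau$ and $|h|\le1$, this gives
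$$
\|P_tg_\ell\|_\omega\le C\Bigl(1\wedge\frac\ell{\sqrt t}\Bigr)\|g_\ell\|_\omega,\qquad
\|\Delta_hP_tg_\ell\|_\omega\le C\Bigl(1\wedge\frac{|h|}{\sqrt t}\Bigr)\Bigl(1\wedge\frac\ell{\sqrt t}\Bigr)\|g_\ell\|_\omega .
$$
Hence
$$
\int_0^\tau\cN(P_tg_\ell)^2\dd t\le C\ell_0^{2\beta}\|g_\ell\|_\omega^2\int_0^\infty t^{-\beta}\Bigl(1\wedge\frac{\ell^2}t\Bigr)\dd t
=C\Bigl(\frac\ell{\ell_0}\Bigr)^{1/2-2\beta}\ell^{3/2}\ell_0^{1/2}\|g_\ell\|_\omega^2 .
$$
Since $\beta<1/4$, the triangle inequality and Cauchy--Schwarz over dyadic $\ell$ finish the proof.
\end{proof}

\begin{lemma}\label{lem:gridhardy}
We have $\sum_\psi a_\psi\int w^2\gamma_\psi\le C\tau^H\cN(w)^2$.
\end{lemma}

\begin{proof}
Fix a dyadic $\ell\le\ell_0$, and let $d_\ell(x)=\dist(x,\frac\ell2\mathbb Z)$. At most four basis functions of scale $\ell$ are nonzero at $x$ or $x+h$. Their increments vanish when $|h|<d_\ell(x)$. Hence
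$$
\sum_{\ell_\psi=\ell}a_\psi\gamma_\psi\le C(\ell\ell_0)^{1/2}\,\omega\,d_\ell^{-2\beta}.
$$
Let $\varphi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$. For each $z\in\frac\ell2\mathbb Z$, apply \eqref{eq:hardy} and Lemma~\ref{lem:kernel}(i) to $\varphi((\cdot-z)/\ell)w$. This gives
$$
\int w^2d_\ell^{-2\beta}\omega\le C\ell^{2H}\sum_z\omega(z)\cA_\ell(w;z)^2\le C\ell^{-2\beta}\cN(w)^2 .
$$
Finally, $\sum_\ell(\ell\ell_0)^{1/2}\ell^{-2\beta}\le C\ell_0^{1-2\beta}=C\tau^H$.
\end{proof}

\begin{lemma}\label{lem:products}
Let $\beta\le\beta'<\mu'<1/4$. Suppose that a random function $g$ satisfies
$$
\|g(x)\|_2+|h|^{-\mu'}\|\Delta_hg(x)\|_2\le A\la x\ra^\kappa,\qquad0<|h|\le1 .
$$
Then $\sum_\psi a_\psi\E\|g\psi\|^2_{\dot H^{\beta'}}\le CA^2$. Moreover, for every Schwartz function $\phi$, the series $g\phi=\sum_\psi\phi_\psi\,g\psi$ converges absolutely in $L^2(\Omega;\HH)$.
\end{lemma}

\begin{proof}
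Write $\ell=\ell_\psi$. For every $h$,
$$
\E\|\Delta_h(g\psi)\|_{L^2}^2\le CA^2\la x_\psi\ra^{2\kappa}\bigl(1\wedge|h|/\ell\bigr)^{2\mu'} .
$$
Integrating against $|h|^{-1-2\beta'}\dd h$ gives
$$
\E\|g\psi\|^2_{\dot H^{\beta'}}\le CA^2\la x_\psi\ra^{2\kappa}\ell^{-2\beta'}.
$$
The first claim follows because $\sum_\ell\ell^{1/2-2\beta'}<\infty$.

For the second, note that $|\phi_\psi|\le C_n\ell^{3/2}\la x_\psi\ra^{-n}$ for every $n$ when $\ell<\ell_0$. Since $\sum_\ell\ell^{1/2-\beta}<\infty$, the series converges absolutely.
\end{proof}

\end{document}
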